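\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[breaklinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Jac}{\operatorname{Jac}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title[Strictly ergodic $C^1$ pseudo-rotations]{Strictly ergodic $C^1$ pseudo-rotations with prescribed measurable dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

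\begin{document}

\begin{abstract}
We prove that every ergodic automorphism of finite entropy, multiplied by a suitable irrational rotation, is isomorphic to a minimal and uniquely ergodic $C^1$ diffeomorphism of the two-torus. In particular, such diffeomorphisms can have any finite entropy. This settles in class $C^1$ the strictly ergodic form of a question of Herman on surfaces. The same construction shows that the invariant measures of a single area-preserving $C^1$ irrational pseudo-rotation of the disk can realize all ergodic systems with a given eigenvalue and bounded entropy.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Entropy and strict ergodicity of pseudo-rotations}

An area-preserving diffeomorphism of the closed disk $\D$ with exactly one periodic point is an \emph{irrational pseudo-rotation}. Bechara Senior, Le Calvez and Pirnapasov \cite{BLP} studied those of class $C^1$ that are $C^1$ conjugate to a rotation on the boundary. They proved that the asymptotic mean action and the asymptotic linking number are constant, by showing that neither quantity can tell one invariant measure from another. They also observed that, for the action, this follows easily in the examples of Fayad and Katok \cite{FK}, which have only three ergodic measures. A more basic problem remains: which invariant measures can a $C^1$ surface diffeomorphism carry in the absence of periodic orbits?

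With slightly more regularity there is a strong restriction.

\begin{thm}[Katok \cite{Ka}]\label{katok}
A $C^{1+\varepsilon}$ diffeomorphism of a compact surface with positive topological entropy has infinitely many periodic points.
\end{thm}

A homeomorphism is \emph{strictly ergodic} if it is minimal and has a unique invariant probability measure. Herman asked whether minimality, or strict ergodicity, of a diffeomorphism is compatible with positive entropy \cite[p.~141]{Ka}, and he found a minimal example in dimension four \cite{He}. Rees \cite{Re} constructed a minimal homeomorphism of $\T^2$ with positive entropy. B\'eguin, Crovisier and Le Roux \cite{BCL} obtained strictly ergodic ones. In fact they realized measurably, by a minimal homeomorphism of $\T^2$, the product of a minimal rotation of $\T^2$ with any homeomorphism of a Cantor set. They asked for the best possible regularity of such examples, and mentioned the class $C^1$ explicitly \cite[\S1.2]{BCL}.

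\begin{ques}\label{ques}
Is there a strictly ergodic $C^1$ diffeomorphism of $\T^2$ with positive topological entropy?
\end{ques}

We show that there is, and that its measurable dynamics can be prescribed.

\begin{defn}
Let $\mathcal A$ be the set of irrational $\alpha\in\T=\R/\Z$ whose continued fraction denominators satisfy $q_n^4\le q_{n+1}\le q_n^{N}$ for some $N$ and all large $n$. Given a finite alphabet $A$, let $S$ be the product of the rotation $R_\alpha$ and the shift on $\T\times A^\Z$.
\end{defn}

The set $\mathcal A$ is uncountable and dense, and it consists of Diophantine numbers.

\begin{thm}\label{main}
Let $\alpha\in\mathcal A$, and let $Y\subset\T\times A^\Z$ be a closed $S$-invariant set carrying a unique invariant probability measure $\nu$. Then there is a strictly ergodic $C^1$ diffeomorphism $f$ of $\T^2$ which, with its invariant measure, is isomorphic to $(Y,S,\nu)$. Moreover, $f$ is a $C^1$ limit of smooth conjugates of the rotation $(\theta,y)\mapsto(\theta+\alpha,y)$.
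\end{thm}

\begin{cor}\label{real}
Let $T$ be an ergodic automorphism of a Lebesgue probability space with finite entropy. For all but countably many $\alpha\in\mathcal A$, the product $R_\alpha\times T$ is isomorphic to a strictly ergodic $C^1$ diffeomorphism of $\T^2$. In particular, every $h\in[0,\infty)$ is the topological entropy of such a diffeomorphism.
\end{cor}

\begin{rem}
Finite entropy is necessary for a $C^1$ model, and by Theorem \ref{katok} the class $C^1$ cannot be replaced by any $C^{1+\varepsilon}$. The diffeomorphisms in Theorem \ref{main} are pseudo-rotations of the torus, since unique ergodicity reduces the rotation set to a point. We do not claim that they preserve area, and we do not know whether the rotation factor can be removed.
\end{rem}

\subsection{The invariant measures of a pseudo-rotation of the disk}

The construction has an area-preserving version, which belongs to the class studied in \cite{BLP}.

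\begin{thm}\label{disk}
Let $\alpha\in\mathcal A$ and $h<\infty$. There is an area-preserving $C^1$ irrational pseudo-rotation $f$ of $\D$, equal to the rotation of angle $2\pi\alpha$ near the center and near the boundary, with the following property. Every ergodic automorphism of entropy at most $h$ having $e^{2\pi i\alpha}$ as an eigenvalue is isomorphic to $(f,\mu)$ for some $f$-invariant probability measure $\mu$.
\end{thm}

By \cite{BLP}, all these measures have the same action. So the rigidity of action and linking coexists with very flexible measurable dynamics. Some arithmetic condition is needed in Theorem \ref{disk}, because pseudo-rotations with very Liouville rotation number are $C^0$-rigid and have zero entropy \cite{Br,AFLXZ,WY}. Non-rigid $C^1$ pseudo-rotations were recently constructed in \cite{LWY,WY} from Denjoy dynamics on the boundary.

The proofs follow the scheme of conjugating a rotation along towers, due to Anosov and Katok \cite{AK} and to Rees \cite{Re}, see also \cite{BCL}. We use the digits of the position of a point as a memory. Each stage of the construction carries digits, at bounded speed, to the places where the previous stage reads them. This is done by shears, applied at times when the previous conjugacy is so anisotropic that they become $C^1$-small. That mechanism goes back to Newhouse \cite{Ne}, see also \cite{BCF}. In the second half of the tower all shears are undone in reverse order, as in reversible computation \cite{Be}. To avoid losing half of the information at each stage, every stored letter has two halves. One is read on the way out and the other on the way back.

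Unique ergodicity requires control of all orbits, including those that carry no legal digits. We use \emph{sieves}, which expel a point from the region of the shears as soon as it fails to carry a legal letter, and \emph{funnels}, which send the points outside that region to a legal letter. The funnels are in the spirit of Fathi and Herman \cite{FH}.

We end the introduction by deducing the corollary.

\begin{proof}[Proof of Corollary \ref{real}]
By Krieger's theorem \cite{Kr2}, an ergodic automorphism of finite entropy is isomorphic to a uniquely ergodic subshift $X$ over a finite alphabet. For all but countably many $\alpha$, no $e^{2\pi ik\alpha}$ with $k\ne0$ is an eigenvalue of $T$. The product measure on $Y=\T\times X$ is then ergodic. It is the average of the rotated copies of any invariant measure on $Y$, so it is the only invariant measure (this argument is from \cite{Fu}). Now apply Theorem \ref{main}. For the last assertion, take a Bernoulli shift of entropy $h$ and use the variational principle.
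\end{proof}

{\bf Structure of the article:} Section 2 sets up the towers and the coding, and proves two lemmas on shears. Section 3 constructs the conjugacies, the sieves and the funnels. Section 4 passes to the limit and proves Theorems \ref{main} and \ref{disk}.

\section{Preliminaries}

We fix $\alpha\in\mathcal A$, an alphabet $A=\{0,1\}^d$ with $d\geq1$, and a nonempty closed $S$-invariant set $Y\subset\T\times A^\Z$. Any finite alphabet embeds in such an $A$. We treat two cases together: the \emph{dissipative case} leads to Theorem \ref{main}, and the \emph{conservative case} to Theorem \ref{disk}.

We only consider \emph{stages} $n\ge n_0$, where $n_0$ is large in terms of $\alpha$ and $d$. Constants $C$ do not depend on $n$. We write $R(\theta,y)=(\theta+\alpha,y)$ and identify $c\in\T$ with $(c,0)\in\T^2$. The closed square with center $z$ and half-side $b$ is denoted by $Q(z,b)$.

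\subsection{Towers}

Write $q_{n+1}=a_{n+1}q_n+q_{n-1}$, and let $\beta_n$ be the distance from $q_n\alpha$ to $\Z$. Recall that $\beta_{n-1}=a_{n+1}\beta_n+\beta_{n+1}$ and $1/(2q_{n+1})<\beta_n<1/q_{n+1}$. The first $q_n$ translates by $\alpha$ of an open interval of length $\beta_{n-1}$ are disjoint.

Choose inductively open intervals $I_n$ of length $\beta_{n-1}$ such that the consecutive intervals
\[
J_j=I_{n+1}+jq_n\alpha,\qquad -3\le j\le a_{n+1}-4,
\]
lie in $I_n$. We call them the \emph{columns} of $I_n$. The interval $I_{n+1}$ is at distance at least $3\beta_n$ from the complement of $I_n$, and the $I_n$ shrink to a point $\theta_*$.

Put $W_n=\lceil2^{-n}a_n\rceil$, and let $K_n=2000G_n$ be the largest multiple of $2000$ not exceeding $a_n-4W_n$. Then $W_{n+1}\ge2^{-n-2}q_n^3$, and $q_n$ grows faster than any exponential in $n$.

At stage $n$ we cut the times $0\le t<q_n$ into \emph{passages} $jq_{n-1}\le t<(j+1)q_{n-1}$, and we use the following terms.
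\begin{itemize}
\item For $0\le i<K_n$, the passage with $j=W_n+i$ is the \emph{working passage} $i$. The working passage $K_n-1-i$ is its \emph{mirror}.
\item A working passage $i<K_n/2$ is \emph{vertical} if $i$ is even and \emph{horizontal} if $i$ is odd. Its mirror has the same type.
\item The working passages form $2G_n$ \emph{epochs} of $1000$ consecutive passages. The epochs have \emph{depths} $0,1,\dots,G_n-1,G_n-1,\dots,1,0$. The first $G_n$ epochs are \emph{ascending} and the others \emph{descending}. We write $k(t)$ for the depth of the epoch containing the time $t$.
\item A time is \emph{regular} if it lies in a working passage with $2000\le i<K_n-2000$. A point $\theta\in\T$ is \emph{$n$-regular} if $\theta\in I_n+t\alpha$ for some regular time $t$.
\end{itemize}
The proportion of regular times and the measure of the set of $n$-regular points are both $1-O(2^{-n})$.

\subsection{Letters and cores}

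Put $B=64$ and
\[
\ell_{n_0}=10^5d\,q_{n_0-1},\qquad \ell_{n+1}=(\ell_n-n)(K_n-9).
\]
Let $\gamma_n=\ell_n$ in the dissipative case and $\gamma_n=100\ell_n$ in the conservative case. Set
\[
P_n=70\ell_n+10\gamma_n,\qquad \sigma_n=B^{100\ell_n-n},\qquad D_n=\diag(B^{50\ell_n},B^{-50\ell_n}).
\]
From one stage to the next, the ratio $\ell_n/q_{n-1}$ is multiplied by a factor $1-O(2^{-n})$ that is less than $1$. Hence
\begin{equation}\label{sizes}
10^4dq_{n-1}\le\ell_n\le10^5dq_{n-1},\qquad 3\ell_n+G_nP_n\le\ell_{n+1}\le K_n\ell_n\le1.01\,\ell_{n+1}.
\end{equation}
In particular, $B^{\ell_n}$ dominates every fixed power of $q_{n+2}$.

A word of length $q_n$ is \emph{admissible} if it equals $x_0\cdots x_{q_n-1}$ for some $(\theta,x)\in Y$ with $\theta\in I_n$. The restriction of an admissible word of stage $n+1$ to a working passage is admissible at stage $n$. A \emph{letter} of stage $n$ is a pair $w=(w^0,w^1)$ of admissible words. It consists of $2dq_n$ bits.

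For $1\le k<G_n$, \emph{page} $k$ is the set of integers in $[2\ell_n+kP_n,\,3\ell_n+kP_n]$. We assign distinct \emph{positions} in these pages to the $2dq_n$ bits, independently of $w$:
\begin{itemize}
\item for $2000\le i<K_n/2$, the bits of $w^0$ and $w^1$ that lie in the working passage $i$ or in its mirror go to page $\lfloor i/2000\rfloor$;
\item all other bits go to pages $k>G_n/2$.
\end{itemize}
The first rule puts at most $8000dq_{n-1}$ bits in each page, and the second concerns $O(2^{-n}dq_n)$ bits. So there is enough room, by \eqref{sizes}. Define
\[
\val_k(w)=\sum(\text{bit})\,B^{-\text{position}},
\]
where the sum runs over the bits in pages $1,\dots,k$. Thus $\val_0=0$. We write $\val=\val_{G_n-1}$.

For $0\le i<K_{n+1}$, the column $J_{W_{n+1}+i}$ of $I_n$ contains two \emph{sites} of stage $n$. The \emph{main site} is its center, and the \emph{parking site} is its center plus $\beta_n/4$. Such a site $c$ has \emph{side} $\epsilon(c)=0$ if $i<K_{n+1}/2$, and $\epsilon(c)=1$ otherwise. Distinct sites are at least $\beta_n/4$ apart. All sites are at distance at least $2^{-n-2}\beta_{n-1}$ from the ends of $I_n$.

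For $0\le k<G_n$, omitting the index $n$ on the left, put
\[
b_k=B^{1-2\ell_n-(k+1)P_n},\qquad \hat b_k=B^{\gamma_n+1}b_k,\qquad \rho_k=B^{3\gamma_n}b_k.
\]
The \emph{cores} of stage $n$ and depth $k$ are the squares
\[
Q_k(c,w)=Q(c+\val_k(w),\rho_k),
\]
where $c$ is a site and $w$ is a letter. From the definitions,
\begin{equation}\label{nest}
Q_{k+1}(c,w)\subset Q(c+\val_k(w),b_k)\subset Q_k(c,w),\qquad \rho_k\le B^{-70\ell_n}.
\end{equation}
The centers of distinct cores of depth $k$ are at least $B^{70\ell_n}\rho_k$ apart. A core of depth $G_n-1$, called a \emph{deepest} core, determines $c$ and $w$.

\subsection{Shears}

We use local coordinates $(u,v)$ parallel to $(\theta,y)$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1/2,1/2]$ and is supported in $(-1,1)$.

\begin{lem}\label{shear}
Let $b>0$, and let $\varphi:\R\to\R$ be smooth with $|\varphi|\le3b$ and $|\varphi'|\le\sigma_n$. There is a smooth diffeomorphism $e$ of $\R^2$, supported in $Q(0,B^{\gamma_n}b)$, such that $e(u,v)=(u,v+\varphi(u))$ on $Q(0,b)$ and
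\[
\|D_n\,De\,D_n^{-1}-I\|\le C2^{-n}.
\]
Its Jacobian is $1$ in the conservative case and $1+O(B^{-\ell_n})$ in the dissipative case. The same holds for the horizontal shear $(u+\varphi(v),v)$, with $D_n^{-1}$ in place of $D_n$.
\end{lem}

\begin{proof}
Put $r=B^{\gamma_n}b$. In the dissipative case take
\[
e(u,v)=\big(u,\;v+\varphi(u)\chi(u/r)\chi(v/r)\big).
\]
The added term has $u$-derivative at most $2\sigma_n$ and $v$-derivative $O(B^{-\ell_n})$. Conjugation by $D_n$ divides the first by $B^{100\ell_n}$ and leaves the second unchanged.

In the conservative case take the time-one map of the vector field $(-F_v,F_u)$, where
\[
F(u,v)=\chi(u/2b)\,\chi(v/r)\int_0^u\varphi.
\]
We have $|F_{uu}|\le C\sigma_n$, $|F_{uv}|\le CB^{-\gamma_n}$ and $|F_{vv}|\le CB^{-2\gamma_n}$. So the Hessian of $F\circ D_n^{-1}$ is $O(B^{-n})$, which gives the estimate. Trajectories starting in $Q(0,b)$ stay, up to time one, in the region where both cut-offs equal $1$.
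\end{proof}

Write $L(s)=\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$ and $U(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.

\begin{lem}\label{diag}
Let $\sigma\ge1$, $k\ge1$ and $\sigma^{-2k}\le\lambda\le\sigma^{2k}$. Then
\[
\diag(\lambda,1/\lambda)=U(s_{2k+3})L(s_{2k+2})\cdots U(s_1)L(s_0)
\]
for some numbers $s_j$ with $|s_j|\le\sigma$.
\end{lem}

\begin{proof}
For $s\ge0$, the matrix $U(s)L(s)$ is symmetric with nonnegative entries. Write its $k$-th power as $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$. Since the power commutes with $U(s)L(s)$, we have $a-c=sb\ge0$. Together with $ac-b^2=1$, this gives $0\le b/a\le1$. Moreover,
\[
\diag(a,1/a)=L(-b/a)\,(U(s)L(s))^k\,U(-b/a).
\]
The entry $a$ is continuous in $s$, equals $1$ at $s=0$, and is at least $s^{2k}$. So it takes every value in $[1,\sigma^{2k}]$ for some $s\le\sigma$. For $\lambda<1$ take inverses. In both cases, pad the product with two identity factors.
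\end{proof}

\section{The conjugacies and their properties}

We construct smooth diffeomorphisms $H_n$ of $\T^2$ and put $f_n=H_nRH_n^{-1}$.

\begin{defn}\label{adapted}
The diffeomorphism $H_n$ is \emph{adapted} if it is the identity on $I_n\times\T$ and each working passage $j$ of stage $n$ contains a \emph{peak time} $t_j$, different from its first time, with the following property. The map $H_nR^{t_j}$ is affine on each core of depth $k(t_j)$. Its linear part there is $D_n$ if the passage is vertical, and $D_n^{-1}$ if it is horizontal.
\end{defn}

For $n=n_0$, choose any peak times. Let $H_{n}$ be $R^{t_j}\psi_jR^{-t_j}$ on $R^{t_j}(I_n\times\T)$, and the identity elsewhere. Here $\psi_j$ is an area-preserving diffeomorphism that is affine with the required linear part on each core of depth $k=k(t_j)$, and is supported in the disjoint concentric squares of half-side $B^{60\ell_n}\rho_k$. It is obtained by cutting off a quadratic Hamiltonian.

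For the rest of this section, assume that $H_n$ is adapted. Objects of stage $n$ are called \emph{old}, and those of stage $n+1$ \emph{new}. We write $\ell,P,\gamma,b_m,\hat b_m,\rho_m$ for the old parameters and $\ell',P',\rho_k'$ for the new ones. We put
\[
W=W_{n+1},\qquad K=K_{n+1},\qquad M=496G_n,\qquad \kappa=B^{-2\ell'}.
\]
Note that $50\ell M=12.4\,K_n\ell\ge12\ell'$.

We use coordinates $(u,v)$ on $I_{n+1}\times\T$ centered at the midpoint of $I_{n+1}$. The translation $R^{(W+i)q_n}$ takes the origin to the old main site in the column $J_{W+i}$. Through these translations we regard the old cores as subsets of $I_{n+1}\times\T$ that do not depend on $i$. Those at the main site are the squares $Q(\val_m(w),\rho_m)$. Finally, we fix an old letter $w_*$.

\subsection{Moving the bits}

Let $c$ be a new site and $w$ a new letter. For $2000\le i<K/2$, let $w[i]$ be the old letter formed by the restrictions of $w^{\epsilon(c)}$ to the working passage $i$ and to its mirror, in this order. Put $w[i]=w_*$ for $i<2000$, and $w[i]=w[K-1-i]$ for $i\ge K/2$.

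For $2000\le i<K/2$, a bit of $w[i]$ has a position $p$ as a bit of an old letter. It also has a position as a bit of $w$, which we call its \emph{home}. For an integer $0\le r\le MK/2$, consider
\[
p+50\ell\cdot\dist\big(r,[iM,(i+1)M-1]\big)+
\begin{cases}1/3&\text{if }r<iM,\\0&\text{if }iM\le r<(i+1)M,\\2/3&\text{if }r\ge(i+1)M.\end{cases}
\]
Let $p_r(i,p)$ be this number if it is less than $2\ell'-1$, and this number plus $\ell$ otherwise. The \emph{position at step $r$} of the bit is the minimum of $p_r(i,p)$ and its home. All other bits of $w$ stay at home. Thus $w[i]$ leaves home, occupies its old positions during $M$ steps, and returns.

At each step, different bits have different positions in $\frac13\Z$. Indeed, old positions are at most $\ell'<50\ell M$, and homes exceed $2\ell'$. So an integer position is either a home or an old position of the only letter at rest. Two moving bits with the same fractional part have different values of $p+50\ell\cdot\dist$.

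Define
\[
x^k_r(c,w)=\kappa c+\sum(\text{bit})\,B^{-\text{position at step }r}+
\begin{cases}\val(w_*)&\text{if }1\le r<2000M,\\0&\text{otherwise,}\end{cases}
\]
where the sum runs over the bits whose home lies in the new pages $1,\dots,k$. This number depends only on $r$ and on the new core $Q_k(c,w)$.

\begin{lem}\label{schedule}
\begin{enumerate}
\item For $r\le1000(k+1)M$, we have $x^{k+1}_r-x_r^k=\val_{k+1}(w)-\val_k(w)$.
\item The numbers $x_r^k$ attached to two distinct new cores of depth $k$ are at least $B^{70\ell'}\rho_k'$ apart. From step $r$ to step $r+1$, their distance changes by a factor at most $B^{53\ell}$.
\item Let $i<K/2$ lie in the new epoch of depth $k$, and let $0\le m<G_n$. If $iM+248m\le r\le(i+1)M-248m$, then $|x_r^k-\val_m(w[i])|\le b_m/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A bit of $w[i]$ with home in page $k+1$ has $i\ge2000(k+1)$. Hence
\[
p_r(i,p)\ge50\ell\cdot1000(k+1)M\ge12000(k+1)\ell'\ge3\ell'+(k+1)P',
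\]
and the bit is at home.

(2) Let $\Delta_r$ be the first position at which the two sums differ, where different sites count as a difference at the position $2\ell'$. No bit has its position in $[2\ell'-1,2\ell'-1+\ell)$. Distinct sites are at least $\beta_{n+1}/4\geq B^{3-\ell}$ apart. Since $B^{1/3}=4$, the distance between the two numbers therefore lies between $B^{-\Delta_r-\ell}$ and $2B^{-\Delta_r}$. The inequality $\Delta_r\le3\ell'+kP'$ now gives the first assertion.

For the second it suffices to show that $|\Delta_{r+1}-\Delta_r|\le51\ell+1$. Every position and every $p_r(i,p)$ changes by at most this amount. If the two sites have the same side, then $\Delta_r$ is the minimum of the positions of a fixed set of bits, and of $2\ell'$ if the sites differ. If the sides differ, then the sites differ, and all homes exceed $2\ell'$. So $\Delta_r$ is the minimum of $2\ell'$ and of the numbers $p_r(i,p)$ for a fixed set of pairs $(i,p)$. The bound follows in both cases.

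(3) Suppose that $m\ge1$. Then $w[i]$ occupies its old positions. Its home lies in page $\lfloor i/2000\rfloor\le k$, and for $i<2000$ the last term of $x_r^k$ plays its role. Every other bit is at home, or has position at least
\[
2\ell+P+50\ell\cdot248m\ge2\ell+(m+1)P.
\]
Homes and $2\ell'$ also exceed this bound, by \eqref{sizes}. If $m=0$, all positions are at least $2\ell+P$. In both cases $|x_r^k-\val_m(w[i])|\le4B^{-2\ell-(m+1)P}\le b_m/2$.
\end{proof}

\subsection{The inductive step}\label{step}

We choose diffeomorphisms $e_t$ of $I_{n+1}\times\T$ for $0<t<(a_{n+1}-3)q_n$, called \emph{moves}. We put $g_0=\id$ and $g_t=e_t\circ\dots\circ e_1$. A move is the identity unless otherwise specified. Every nontrivial move will be of one of two kinds.
\begin{itemize}
\item[(M1)] The time $t$ is a multiple of $q_n$, and $\|De_t-I\|\le C2^{-n}$.
\item[(M2)] The time is $t=(W+i)q_n+t_j$, with $0\le i<K$ and $t_j$ an old peak time. The move is supported in the interior of the old cores of depth $k(t_j)$ at the main site. Moreover, $\|\Lambda\,De_t\,\Lambda^{-1}-I\|\le C2^{-n}$, where $\Lambda=D_n^{\pm1}$ is the linear part at $t_j$ in Definition \ref{adapted}.
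\end{itemize}

\emph{Step 1: collecting the sites.}
Put $\eta=2^{-n-3}$ and $N=\{|u|\le(1/2-\eta/4)\beta_n\}$. The new sites satisfy $|c|\le(1/2-\eta)\beta_n$. Let $F$ be the product of $uv$ and a cut-off that equals $1$ on $Q(0,(1/2-\eta/2)\beta_n)$ and is supported in $Q(0,(1/2-\eta/4)\beta_n)$. We can arrange that $\|D^2F\|\le C4^n$. Near the segment containing the sites, the forward Hamiltonian flow of $F$ is $(e^{-\tau}u,e^\tau v)$.

Take $\tau=\log(1/\kappa)/W\le C2^n/q_n^2$. For $j=1,\dots,W$, the move $e_{jq_n}$ is the time-$\tau$ map of $F$ followed by a correction. In the square of half-side $\kappa\beta_{n+1}/20$ about each point $e^{-j\tau}c$, the correction is the inverse linear map, cut off by a Hamiltonian in the same way. These squares are disjoint and are much larger than the new cores of depth $0$.

The moves are area-preserving and satisfy (M1). Their product $g_{Wq_n}$ is a translation on each new core of depth $0$, and it takes the center $c$ to $\kappa c=x^0_0$.

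\emph{Step 2: the first half of the working passages.}
Let $i<K/2$ lie in the new epoch of depth $k$. Suppose that, at the start of the working passage $i$, the map $g_t$ is a translation on each new core of depth $k$ and takes its center to $x^k_{iM}$. We arrange the same at the end of the passage, with $x^k_{(i+1)M}$. By \eqref{nest} and Lemma \ref{schedule}(1), this property then passes from one epoch to the next. The current images of the centers are called the \emph{marked points}.

The passage contains $K_n$ old peak times, $1000$ in each old epoch. Group them into \emph{rounds} of four consecutive peaks. The first and last rounds of each old epoch are \emph{pauses}. Each of the other $248$ rounds advances the step $r$ by one. The move at a peak time is a local shear, followed at some peaks by a transport.

\emph{Transports.} Consider a round from step $r$ to step $r+1$ in an old epoch of depth $m$. By Lemma \ref{schedule}(3), the numbers $x_r^k$ and $x_{r+1}^k$ are within $b_m/2$ of the center of one old core of depth $m$. Write them as $x$ and $x'$ relative to this center. The round contains three consecutive peaks of types vertical, horizontal, vertical. We use them to move each marked point along
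\[
(x,0)\mapsto(x,x')\mapsto(x',x')\mapsto(x',0).
\]
By Lemma \ref{schedule}(2), the functions $x\mapsto x'$, $x'\mapsto x'-x$ and $x'\mapsto-x'$ are $2B^{53\ell}$-Lipschitz on the finite sets concerned. Extend them to smooth functions bounded by $b_m$, with derivative at most $\sigma_n$, that are constant within $B^{60\ell'}\rho'_k$ of each point of these sets. Then apply Lemma \ref{shear} with $b=b_m$. The resulting maps are supported in the concentric square of half-side $\hat b_m/2$. They are translations within $B^{60\ell'}\rho'_k$ of each marked point.

\emph{Local shears.} Since $50(\ell+\ell')\le(100\ell-n)(K_n/2-4)$, Lemma \ref{diag} provides slopes $s_0,\dots,s_{K_n/2-1}$, bounded by $\sigma_n$, such that
\[
U(s_{K_n/2-1})\cdots U(s_1)L(s_0)=D_nD_{n+1}^{\pm1}.
\]
We take the sign $+$ if the new passage $i$ is vertical, and $-$ otherwise. Put $s_{K_n-1-j}=-s_j$. Attach to the old peak $t_j$ the matrix $L(s_j)$ or $U(s_j)$, according to its type. The product of all $K_n$ matrices is the identity. Every partial product has norm at most $(1+\sigma_n)^{K_n/2}\le B^{51\ell'}$ for the supremum norm.

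At the peak $t_j$, apply this matrix on the square of half-side $B^{51\ell'}\rho'_k$ about each marked point. Cut it off by Lemma \ref{shear}, with $b=\sigma_nB^{51\ell'}\rho'_k$. The supports have half-side at most $B^{52\ell'}\rho_k'$. So they are disjoint, and they are much smaller than $b_{G_n-1}$.

These moves satisfy (M2). On each new core of depth $k$, the map $g_t$ remains affine, and its linear part is the current partial product. At the end of the passage it is again a translation, as required.

\emph{Step 3: the way back.}
For $i\ge K/2$, the move at time $(W+i)q_n+t_j$ is the inverse of the move at time $(W+K-1-i)q_n+t_{K_n-1-j}$. Mirror passages have the same type and depth, so (M2) holds. At the times $jq_n$ with $W+K\le j<2W+K$, we undo the moves of Step 1 in reverse order. After this, $g_t=\id$.

\emph{Step 4: the sweep.}
This step is performed in the dissipative case only. Let $X$ be a vector field on $\T$ with $|X|,|X'|\le C$ and flow $X^\tau$, and let $|L|\le Cq_n$. Given $j_0$, choose a smooth monotone function $\tau$ on $I_n$ that equals $0$ on the columns $J_j$ with $j\le j_0$ and $L$ on those with $j\ge j_0+W$. We require
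\[
|\tau'|\le C|L|/(W\beta_n),\qquad|\tau''|\le C|L|/(W\beta_n)^2.
\]
Let $\tau_j$ be the restriction of $\tau$ to $J_j$, translated to $I_{n+1}$. The \emph{ramp} with data $(X,L)$ consists of the moves
\[
e_{jq_n}(u,v)=\big(u,\;X^{\tau_j(u)-\tau_{j-1}(u)}(v)\big),\qquad j_0<j\le j_0+W.
\]
Their product is $(u,X^L(v))$. They satisfy (M1), because
\[
|\tau_j-\tau_{j-1}|\le Cq_n/W,\qquad|\tau_j'-\tau_{j-1}'|\le Cq_n/(W^2\beta_n)\le C4^n/q_n.
\]
The \emph{sweep} is the ramp with $X=\partial_v$, $L=1$ and $j_0=2W+K$. Its product is the identity.

Now define $h=R^tg_tR^{-t}$ on $R^t(I_{n+1}\times\T)$ for $0\le t<(a_{n+1}-3)q_n$, and $h=\id$ elsewhere. Put $H_{n+1}=H_n\circ h$.

\begin{prop}\label{induct}
The map $h$ is a smooth diffeomorphism that changes $\theta$ by at most $\beta_n$. Moreover:
\begin{enumerate}
\item $H_{n+1}$ is adapted, with peak times $(W+i)q_n+t_{K_n/2-1}$.
\item $f_{n+1}=E_{n+1}\circ f_n$, where $\|DE_{n+1}-I\|\le C2^{-n}$. The map $E_{n+1}$ is supported in the union of $I_n\times\T$ and of the sets $H_nR^{t_j}(Q)$, where $Q$ is an old core of depth $k(t_j)$. It preserves each of these sets.
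\item Let $t$ lie in the new working passage $i$, of depth $k$. Then $g_t$ is affine on $Q_k(c,w)$, with linear part of norm at most $B^{51\ell'}$. If $t\bmod q_n$ lies in an old epoch of depth $m$, then
\[
g_t(Q_k(c,w))\subset Q(\val_m(w[i]),b_m).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Ramp moves are the only moves without compact support in $I_{n+1}\times\T$. So, near the boundary of this annulus, $g_t$ is a product of ramp moves. During the $j$-th passage, this product is the translate of the restriction to $J_j\times\T$ of one smooth map of $I_n\times\T$. That map is the composition of the maps $(\theta,X^{\tau(\theta)}(y))$ over all ramps, and it is the identity over the first and last columns. Hence the definitions of $h$ over adjacent columns fit together smoothly.

Assertion (3) was obtained in Step 2 for $i<K/2$. It follows for the mirror passages, in which $g_t$ retraces its values.

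For (1), note that $h$ is the identity on $I_{n+1}\times\T$. At the indicated time $t$ we have, on $I_{n+1}\times\T$,
\[
H_{n+1}R^t=H_nR^{t_{K_n/2-1}}\circ R^{(W+i)q_n}\circ g_t.
\]
The map $g_t$ sends a new core of the current depth into a deepest old core, with linear part $D_nD_{n+1}^{\pm1}$. This also holds for $i\ge K/2$, where $g_t$ takes the same value as at the peak time of the mirror passage. The old peak $t_{K_n/2-1}$ is horizontal, so the total linear part is $D_{n+1}^{\pm1}$.

For (2), we have $hRh^{-1}=R^te_tR^{-t}\circ R$ on $R^{t-1}(I_{n+1}\times\T)$. Therefore
\[
E_{n+1}=(H_nR^t)\,e_t\,(H_nR^t)^{-1}\qquad\text{on }H_nR^t(I_{n+1}\times\T),
\]
and $E_{n+1}$ is the identity off the closure of these sets. In case (M1), $H_nR^t$ is a translation. In case (M2), it is affine with linear part $\Lambda$ on each core that meets the support of $e_t$. Both cases give (2).
\end{proof}

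In the conservative case $h$ preserves area. In the dissipative case $\Jac h\le2$, because each $g_t$ is a product of area-preserving maps and of at most $2KK_n$ maps with Jacobian $1+O(B^{-\ell})$.

\subsection{Sieves and funnels}\label{sieves}

This subsection concerns the dissipative case, where $\gamma=\ell$ and $P=80\ell$. We call $n$ \emph{special} if
\begin{equation}\label{special}
\beta_n\max\Jac H_n\le1/n.
\end{equation}
If $n$ is special, we add the moves described below. Otherwise we add nothing, and $\Jac h\le2$. Since $n2^n\beta_n\to0$, there are infinitely many special $n$.

Divide the new working passages $2000\le i<2000+5\lfloor K/11\rfloor$ into five consecutive \emph{segments} of equal length. We place sieves in the third segment and funnels in the other four.

\emph{Sieves.} Let $Q$ be an old core of depth $m<G_n-1$ at the main site, and use coordinates centered at its center. The old cores of depth $m+1$ contained in $Q$ are its \emph{children}. Let $\mathcal C$ be the set of their centers. Choose smooth functions $\psi_1,\psi_2:\R\to[0,1]$, with derivatives bounded by $C/b_{m+1}$, such that:
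\begin{itemize}
\item $\psi_1(u)=0$ if $\dist(u,\mathcal C)\le b_{m+1}$, and $\psi_1(u)=1$ if $\dist(u,\mathcal C)\ge2b_{m+1}$;
\item $\psi_2(v)=0$ if $|v|\le b_{m+1}$, and $\psi_2(v)=1$ if $|v|\ge2b_{m+1}$.
\end{itemize}
Put $\chi_m(u,v)=\chi(u/\rho_m)\chi(v/\rho_m)$. The \emph{sieve} of $Q$ is the first of the following maps followed by the second:
\[
(u,v)\mapsto\big(u,\;v-3\hat b_m\psi_1(u)\chi_m(u,v)\big),\qquad(u,v)\mapsto\big(u-3\hat b_m\psi_2(v)\chi_m(u,v),\;v\big).
\]
The off-diagonal entries of their derivatives are $O(\hat b_m/b_{m+1})=O(B^{81\ell})$. The diagonal entries are $1+O(B^{-2\ell})$. So they satisfy the estimate in (M2) at a vertical and at a horizontal peak, respectively.

In each passage of the third segment, we apply the sieves of all cores of depth $m$ twice. The first time is in the last pause of the ascending old epoch of depth $m$. The second is in the first pause of the descending one. Each time we use a vertical peak and the horizontal peak that follows it, and we compose with the move already present there.

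By Lemma \ref{schedule}(3), the local shears of these two pauses are supported in the squares $Q(c',b_{m+1})$ with $c'\in\mathcal C$. Both maps of the sieve fix these squares pointwise. So they commute with the local shears, and they do not move the images of the new cores. In Step 3, the sieves are undone together with the other moves of kind (M2).

\emph{Funnels.} Write $\hat b=\hat b_0$ and $\beta=\beta_n$. The \emph{upper funnel} begins with three groups of $W$ moves, placed at the first multiples of $q_n$ in its segment.
\begin{itemize}
\item[(a)] Choose a compactly supported function $\psi:I_{n+1}\to[0,2\hat b]$ with $|\psi'|\le C$. We require $\psi=0$ for $|u|\le\hat b/2$, and $\psi=2\hat b$ for $u\in N$ with $|u|\ge\hat b$. Apply the map $(u,v+\psi(u)/W)$ at $W$ consecutive multiples of $q_n$.
\item[(b)] Apply the ramp with data $(X,\log(1/\hat b))$. Here $X=0$ on $[-1/16,\hat b/2]$, $X(v)=v$ on $[\hat b,\beta/8]$, $X(v)=-v$ on $[\beta/4,7/8]$, and $|X'|\le C$. The product of these moves sends $N\times[\hat b,7/8]$ into $N\times[\beta/8,\beta/4]$.
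\item[(c)] Let $z_*=(\beta/4+\val(w_*),0)$, the center of a deepest old core at the parking site. Let $\Gamma$ be the convex hull of $z_*$ and $N\times[\beta/8,\beta/4]$. It is at distance at least $\beta/30$ from the origin. Cut off the vector field $z\mapsto z_*-z$ in the $(\eta\beta/8)$-neighborhood of $\Gamma$, so that its derivative is at most $C2^n$. Apply its flow for the time $\log(1/\rho_{G_n-1})\le Cq_n$, in $W$ equal moves. Their product sends $\Gamma$ into the deepest core centered at $z_*$.
\end{itemize}
At the last $3W$ multiples of $q_n$ in the segment, we undo (c), (b) and (a) in this order. For (b) we use the ramp with data $(X,-\log(1/\hat b))$. The \emph{lower funnel} is obtained from the upper one by the reflection $v\mapsto-v$. We place upper funnels in the first and fourth segments, and lower funnels in the second and fifth.

All funnel moves satisfy (M1) and fix $Q(0,\hat b/2)$ pointwise. All other moves in their segments are supported in $Q(0,\hat b/2)$. So the two families commute, the moves of each funnel cancel, and the images of the new cores are not affected. \emph{Hence Proposition \ref{induct} remains true for special $n$, with the same proof.}

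Later stages will perturb the orbits slightly, and the next definition allows for this.

\begin{defn}\label{traj}
A \emph{trajectory} is a sequence $z_t\in I_{n+1}\times\T$ such that $z_t=e_t(z_{t-1})$, with one exception. If $t$ is a new peak time and $e_t(z_{t-1})\in g_t(Q)$ for a new core $Q$ of depth $k(t)$, then $z_t$ may be any point of $g_t(Q)$.

A trajectory \emph{reads a letter} in a working passage if there are an old letter $w$ and a site $c$, main or parking, with the following property. Whenever $t$ lies in this passage and $t\bmod q_n$ lies in an old epoch of depth $m$, we have $z_t\in Q_m(c,w)$.
\end{defn}

By Proposition \ref{induct}(3), the exceptional jumps occur during a deepest old epoch, inside a square $Q(\val(w),b_{G_n-1})$. They can therefore be treated as moves supported in such squares.

From the start of the ascending old epoch of depth $m$ to the end of the descending one, all moves preserve each old core of depth $m$. So a trajectory that lies in a deepest old core in the middle of a passage reads a letter in that passage.

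\begin{lem}\label{sieve}
Consider a passage of the third segment and an old core $Q$ of depth $m$ at the main site, with coordinates centered at its center. Suppose that a trajectory lies in $Q$ and satisfies $|v|\le\hat b_m$ at the start of the ascending old epoch of depth $m$. Then either it reads a letter in this passage, or at the end of the descending old epoch of depth $m$ it satisfies
\begin{equation}\label{lost}
u<-\hat b_m\quad\text{or}\quad v<-\hat b_m\quad\text{or}\quad u>\rho_m/4.
\end{equation}
\end{lem}

\begin{proof}
We use descending induction on $m$. For $m=G_n-1$, the trajectory reads a letter. Let $m<G_n-1$. Apart from the two sieves of $Q$, everything that happens in $Q$ during this period is supported in the square of half-side $\hat b_m$. A sieve never increases a coordinate, and it decreases each coordinate by at most $3\hat b_m$. So the first two conditions in \eqref{lost} persist once they hold. By the commutation noted above, we may regard the first sieve as the last operation of the ascending epoch, and the second as the first operation of the descending epoch.

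Just before the first sieve we still have $|v|\le\hat b_m$. If $u<-\hat b_m$ or $u\ge\rho_m/2$, then \eqref{lost} holds at the end. In the remaining cases $\chi_m=1$ at all the points considered below.

If $\dist(u,\mathcal C)\ge2b_{m+1}$, the first map of the sieve gives $v<-\hat b_m$. Otherwise $|u|\le\hat b_m$. If $|v|\ge2b_{m+1}$ after the first map, then the second map gives $u<-\hat b_m$. So we may assume that $|v|<2b_{m+1}$ after the first sieve.

Suppose that the point then lies in no child of $Q$. It does not move until the second sieve, and $\dist(u,\mathcal C)\ge2b_{m+1}$. So the second sieve gives $v<-\hat b_m$.

Suppose instead that it lies in a child. The inductive hypothesis applies, since $2b_{m+1}\le\hat b_{m+1}$. Either the trajectory reads a letter, or it meets the second sieve inside that child while satisfying \eqref{lost} for the child. In the latter case there are two possibilities. If $\dist(u,\mathcal C)>\hat b_{m+1}$, the first map gives $v<-\hat b_m$. If $v<-\hat b_{m+1}$, this remains true after the first map, and the second map gives $u<-\hat b_m$.
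\end{proof}

\begin{prop}\label{reads}
If $n$ is special, every trajectory starting in $N\times\T$ reads a letter in at least $K/20$ working passages.
\end{prop}

\begin{proof}
At the start of each segment the trajectory lies in $N\times\T$. Put $\hat Q=Q(0,\hat b)$. A point outside $Q(0,\hat b/2)$ returns to its place at the end of a funnel segment, and a point inside this square stays inside.

Suppose that the trajectory is outside $\hat Q$ at the start of the first or the fourth segment. Then $v\in[-\hat b,3/4]$ or $v\in[-3/4,\hat b]$ modulo $1$. In the first case, part (a) of the upper funnel sends the point into $N\times[\hat b,7/8]$. Parts (b) and (c) then send it into the deepest core centered at $z_*$. It stays there for at least $\lfloor K/11\rfloor-6W\ge K/20$ passages, and it reads $w_*$ in each of them. In the second case the lower funnel does the same.

Otherwise the trajectory lies in $\hat Q$ at the start and at the end of the third segment. During this segment, every operation is either supported in $\hat Q$ or does not increase any coordinate. So $\max(u,v)\le\hat b$ throughout, and the condition $\min(u,v)<-\hat b$ would persist if it ever held. The trajectory therefore stays in $\hat Q$ during the whole segment. By Lemma \ref{sieve} with $m=0$, it reads a letter in every passage of the segment.
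\end{proof}

\section{Proof of Main Results}

By Proposition \ref{induct}(2), the maps $f_n$ converge in the $C^1$ topology, and their Jacobians stay bounded away from $0$. The limit $f$ is a local diffeomorphism of degree one, hence a $C^1$ diffeomorphism of $\T^2$.

The maps $\pi_n=\theta\circ H_n^{-1}$ satisfy $\pi_n\circ f_n=\pi_n+\alpha$ and $|\pi_{n+1}-\pi_n|\le\beta_n$. So they converge to a continuous map $\pi:\T^2\to\T$ with
\begin{equation}\label{semi}
\pi\circ f=\pi+\alpha,\qquad|\pi-\pi_n|\le2\beta_n.
\end{equation}

By Proposition \ref{induct} and induction, every $E_m$ with $m>n$ is supported in the sets listed there for $E_{n+1}$, and preserves each of them. Hence, for $0<t<q_n$,
\begin{equation}\label{later}
f\circ H_nR^{t-1}=H_nR^t\circ\Phi_t\qquad\text{on }I_n\times\T.
\end{equation}
Here $\Phi_t$ is the identity unless $t$ is a peak time of stage $n$. In that case $\Phi_t$ is supported in the cores of depth $k(t)$ and preserves each of them. Applying \eqref{later} at stage $n+1$, we see that for every $z\in I_{n+1}\times\T$ the sequence
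\begin{equation}\label{orbit}
z_t=(H_nR^t)^{-1}f^t(z)
\end{equation}
is a trajectory in the sense of Definition \ref{traj}.

Let $\Theta$ be the set of $\theta\in\T$ such that each point $\theta+t\alpha$, $t\in\Z$, is $n$-regular for all large $n$. This set is invariant, and it has full Lebesgue measure by the Borel--Cantelli lemma. Put $Y_0=Y\cap(\Theta\times A^\Z)$. Then $Y_0$ has full measure for every $S$-invariant probability measure on $Y$.

Let $\xi=(\theta,x)\in Y$, where $\theta$ is $n$-regular and $(n+1)$-regular. Then $\theta\in I_{n+1}+((W_{n+1}+i)q_n+t)\alpha$, where $t$ is a regular time of stage $n$. Let $c$ be the main site in the column $J_{W_{n+1}+i}$. Let $w$ be the letter of stage $n$ formed by the words that $x$ shows in this working passage and in its mirror, with the earlier word first. Then $w^{\epsilon(c)}=x_{-t}\cdots x_{q_n-1-t}$. Define
\[
Z_n(\xi)=H_nR^t\big(Q_{k(t)}(c,w)\big).
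\]

Proposition \ref{induct}(3) has the following consequence. Let $c$ be any site and $w$ any letter of stage $n+1$. Let $\xi=(\theta,x)\in Y$ satisfy $\theta\in I_{n+1}$ and $x_0\cdots x_{q_{n+1}-1}=w^{\epsilon(c)}$. If $t$ is regular at stage $n+1$ and $t\bmod q_n$ is regular at stage $n$, then
\begin{equation}\label{incl}
H_{n+1}R^t\big(Q_{k(t)}(c,w)\big)\subset Z_n(S^t\xi).
\end{equation}
In particular, $Z_{n+1}(\xi)\subset Z_n(\xi)$ whenever both sets are defined.

Suppose that $\theta$ is regular at the stages $k,\dots,n+1$. Then $Z_n(\xi)$ is the image under $H_k$ of an affine copy of a core of stage $n$. The linear part has norm at most $B^{51(\ell_{k+1}+\dots+\ell_n)}$. By \eqref{nest},
\begin{equation}\label{diam}
\operatorname{diam}Z_n(\xi)\le\operatorname{Lip}(H_k)\,B^{-\ell_n}.
\end{equation}
So, for $\xi\in Y_0$, the compact sets $Z_n(\xi)$ decrease for large $n$ to a single point $\iota(\xi)$.

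\begin{prop}\label{embed}
The map $\iota:Y_0\to\T^2$ is a Borel injection, and $\iota\circ S=f\circ\iota$.
\end{prop}

\begin{proof}
Each $Z_n$ takes finitely many values, on Borel sets, so $\iota$ is Borel. Let $\xi=(\theta,x)\in Y_0$ and let $n$ be large. Since $\theta$ is $(n-1)$-regular, the time $t$ in the definition of $Z_n(\xi)$ is not the last time of its passage. So $Z_n(\xi)$ and $Z_n(S\xi)$ involve the same core, and \eqref{later} gives $f(Z_n(\xi))=Z_n(S\xi)$. This proves equivariance.

On $Z_n(\xi)$, the map $\pi_n$ is within $\beta_n$ of $\theta$. Hence $\pi(\iota(\xi))=\theta$. Suppose that $\iota(\theta,x)=\iota(\theta,x')$, and let $n$ be large. Apply a power of $S$ that changes $t$ into a time of depth $G_n-1$, within the same passage of stage $n+1$. The resulting points are still regular at all stages $\geq n$. Their sets $Z_n$ intersect, so they involve the same deepest core and the same letter. Thus $x$ and $x'$ agree on $[-t,q_n-t)$. As $t$ is regular, these intervals exhaust $\Z$ when $n\to\infty$.
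\end{proof}

\begin{proof}[Proof of Theorem \ref{disk}]
Take $2^d>e^h$ and $Y=\T\times A^\Z$, and use the conservative case. Then $f$ preserves area and equals $R$ outside the annulus $|y|<\beta_{n_0-1}$. By \eqref{semi}, it has no periodic point. Through the map $(\theta,y)\mapsto\sqrt{y+1/2}\,e^{2\pi i\theta}$, it induces an irrational pseudo-rotation of $\D$ that is a rigid rotation near the center and near the boundary.

Consider an ergodic automorphism of entropy at most $h$ with eigenvalue $e^{2\pi i\alpha}$. By Krieger's generator theorem \cite{Kr1}, it has a generating partition indexed by $A$. Together with an eigenfunction, this partition gives an isomorphism with $(S,\nu)$ for some invariant measure $\nu$ on $Y$. By Proposition \ref{embed}, it is isomorphic to $(f,\iota_*\nu)$.
\end{proof}

From now on, $Y$ is uniquely ergodic with measure $\nu$, and we use the dissipative case. Put $\mu_0=\iota_*\nu$. By Proposition \ref{embed}, $(f,\mu_0)$ is isomorphic to $(Y,S,\nu)$.

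\begin{lem}\label{average}
Let $\phi:\T^2\to\R$ be continuous and let $\delta>0$. The following holds for all large $n$. Suppose that, for some site $c$ and letter $w$ of stage $n$, we have $f^t(z)\in H_nR^t(Q_{k(t)}(c,w))$ at all regular times $t$. Then
\[
\Big|\frac1{q_n}\sum_{t=0}^{q_n-1}\phi(f^t(z))-\int\phi\,d\mu_0\Big|\le\delta.
\]
\end{lem}

\begin{proof}
Assume that $|\phi|\le1$, and fix $k_0$ large. By \eqref{diam}, there is $k>k_0$ such that $\phi$ oscillates by at most $2^{-k_0}$ on $Z_k(\xi)$ whenever $\xi$ is regular at the stages $k_0,\dots,k+1$. For such $\xi$, let $\phi_k(\xi)$ be the value of $\phi$ at a point chosen in $Z_k(\xi)$, depending only on this set. Put $\phi_k=0$ elsewhere. Then
\[
\Big|\int\phi_k\,d\nu-\int\phi\,d\mu_0\Big|\le C2^{-k_0}.
\]
The function $\phi_k$ is locally constant except over finitely many values of $\theta$, which form a $\nu$-null set. By unique ergodicity, its Birkhoff averages converge uniformly on $Y$.

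Let $n>k$. Since $w^{\epsilon(c)}$ is admissible, it is the initial word of some $\xi=(\theta,x)\in Y$ with $\theta\in I_n$. Consider the times $t<q_n$ that are regular at stage $n$, whose residue modulo $q_{n-1}$ is regular at stage $n-1$, and so on down to stage $k_0$. They form a proportion $1-O(2^{-k_0})$ of all times. For each of them, \eqref{incl} gives
\[
f^t(z)\in Z_{n-1}(S^t\xi)\subset Z_k(S^t\xi).
\]
So the average of $\phi$ along the orbit of $z$ is within $C2^{-k_0}$ of the average of $\phi_k$ along the orbit of $\xi$. It remains to choose $k_0$, and then $n$, large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V_n$ be the preimage under $\pi$ of the middle third of $I_{n+1}$. If $z\in V_n$, then \eqref{semi} shows that $H_{n+1}^{-1}(z)\in N\times\T$, with $N\subset I_{n+1}$ as in Step 1. Since $H_{n+1}$ is the identity there, $z\in N\times\T$.

\emph{Unique ergodicity.} Let $\mu$ be an ergodic $f$-invariant probability measure, and let $\phi\ge0$ be continuous. The sets $f^t(V_n)$, $0\le t<q_{n+1}$, are disjoint. Moreover $\mu(V_n)=\beta_n/3$, because $\pi_*\mu$ is Lebesgue measure.

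Let $n$ be large and special, and let $z\in V_n$. By Proposition \ref{reads}, the trajectory \eqref{orbit} reads a letter in at least $K_{n+1}/20$ passages. Lemma \ref{average} applies to each of these orbit segments. Therefore
\[
\int\phi\,d\mu\ge\int_{V_n}\sum_{t=0}^{q_{n+1}-1}\phi\circ f^t\,d\mu\ge\frac{\beta_n}{3}\cdot\frac{K_{n+1}}{20}\,q_n\Big(\int\phi\,d\mu_0-\delta\Big).
\]
Since $\beta_nK_{n+1}q_n\to1$ and $\delta>0$ is arbitrary, we obtain $\mu\ge\mu_0/60$. So the invariant measure $\mu_0$ is absolutely continuous with respect to the ergodic measure $\mu$, and $\mu=\mu_0$.

\emph{Minimality.} Every orbit meets $V_n$, and afterwards it undergoes the sweep of Step 4. At the times of the sweep it lies in $I_n\times\T$, where $H_n$ is the identity. Its $y$-coordinate makes a full turn in steps of size at most $C/W_{n+1}$. Letting $n\to\infty$, we find that every orbit closure contains the circle $\{\theta_*\}\times\T$.

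If $\pi(z)=\theta_*$, then $\pi_n(z)\in I_n$ by \eqref{semi}, so $z\in I_n\times\T$ for every $n$. Thus this circle contains $\pi^{-1}(\theta_*)$. It follows that every orbit closure contains $\pi^{-1}(\theta_*+t\alpha)$ for all $t\in\Z$.

By \eqref{semi}, each fiber $\pi^{-1}(\theta)$ is contained in $H_n([\theta-2\beta_n,\theta+2\beta_n]\times\T)$. For special $n$, this set has area at most $4/n$ by \eqref{special}. So no fiber has an interior point. The image under $\pi$ of an open disk is therefore a nondegenerate interval, and it contains some $\theta_*+t\alpha$. Hence every orbit closure meets every open disk, and $f$ is minimal.
\end{proof}

\end{document}
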